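\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\pr{\mathop{\rm pr}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\Div{\mathop{\rm div}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\begin{document}
\title{An Angle Criterion for Minimal Submanifolds with Two Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines which pairs of disjoint affine $m$-planes in $\R^N$, for $m\geq3$ and any $N$, are the two ends of a connected orientable minimal $m$-fold. Such an $m$-fold exists \emph{if and only if the principal angles between the planes add up to less than $\pi$}. In codimension one the problem was solved by Schoen \cite{Schoen}: the ends are parallel and the $m$-fold is a catenoid. In higher codimension the only other examples we know of with two planar ends and $m\geq3$ are the special Lagrangian necks of Lawlor \cite{Lawlor}, whose planes meet and satisfy an equality of angles. We fill the whole range between these two cases with explicit examples, obtained by evolving ellipsoids.

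In $\S$\ref{planes} we define the angle sum $\Theta$ of two oriented planes and say what it means for a minimal neck to join them. Earlier work is reviewed in $\S$\ref{review}. In $\S$\ref{evolution} minimality is written as a second-order evolution equation.

In $\S$\ref{ellipsoids} we restrict this equation to ellipsoids and solve it, which gives an $m$-dimensional family of embedded necks in $\R^{2m+1}$. The angles between their ends turn out to be the gradient of a strictly convex function of the parameters. From this we deduce the central result, Theorem \ref{existence}: any two disjoint planes with $\Theta<\pi$ are joined by one of these necks. The converse is proved in $\S$\ref{converse}, with no hypothesis of embeddedness or stability and no topological hypothesis beyond orientability. The two halves are combined in Theorem \ref{main}.

The last section, $\S$\ref{local}, treats the local form of the problem. We show that stationary integral cycles close to a transverse pair of planes with $\Theta>\pi$ split into two smooth graphs. Consequently, when $N>2m$, a transverse pair is a limit of connected embedded oriented minimal $m$-folds exactly when $\Theta\leq\pi$.

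\section{Pairs of Planes and Minimal Necks}
\label{planes}

Throughout, $m\geq3$ and $B_r$ is the open ball of radius $r$ about $0$ in $\R^N$. We identify an oriented linear $m$-plane with its unit simple $m$-vector, and write $G$ for the set of these. Thus $-P$ is $P$ with the opposite orientation. The following normal form may be found in \cite[Chapter 7]{Harvey}.

\begin{dfn}
\label{angles}
Let $P,Q\in G$. After enlarging $\R^N$ if necessary, there are orthonormal vectors $e_1,\ldots,e_m,e_1',\ldots,e_m'$ such that
\begin{equation}
\label{normalform}
P=e_1\wedge\ldots\wedge e_m,\qquad
Q=\bigwedge_{j=1}^m(\cos\theta_j\,e_j+\sin\theta_j\,e_j'),
\end{equation}
where $0\leq\theta_1\leq\ldots\leq\theta_m$ and $\theta_{m-1}+\theta_m\leq\pi$. The $\theta_j$ are unique and are called the \emph{characterising angles}. The \emph{angle sum} is
$$\Theta(P,Q)=\theta_1+\ldots+\theta_m.$$
We call the pair \emph{transverse} if $P\cap Q=\{0\}$. For oriented affine planes $\cP,\cQ$ we always write $P,Q$ for the parallel linear planes, and set $\Theta(\cP,\cQ)=\Theta(P,Q)$.
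\end{dfn}

Let $\beta_1\leq\ldots\leq\beta_m\leq\frac{\pi}{2}$ be the principal angles of the unoriented planes. Then $\theta_j=\beta_j$ for $j<m$, and $\theta_m$ is $\beta_m$ or $\pi-\beta_m$ according as $\langle P,Q\rangle\geq0$ or $\langle P,Q\rangle\leq0$. Hence $\Theta$ is continuous, and its least value over the choices of orientation is $\beta_1+\ldots+\beta_m$.

\begin{dfn}
\label{neck}
Let $\cP,\cQ$ be oriented affine $m$-planes in $\R^N$. A \emph{neck joining $\cP$ to $\cQ$} is a connected, oriented, properly immersed minimal $m$-fold $M$ without boundary which, outside a compact set, consists of two \emph{ends} of the following form. Each is the graph of a normal vector field $v$ over the complement of a compact set in one of the planes, with $|v|+|\nabla v|\rightarrow0$ at infinity. One end is oriented as $-\cP$ and the other as $\cQ$.
\end{dfn}

With these signs a catenoid joins two parallel planes with $\Theta=0$. No rate of decay is assumed, because one follows from the equation.

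\begin{prop}
\label{decay}
On each end of a neck, $|v|+|x||\nabla v|=O(|x|^{-\gamma})$ for every $\gamma\in(0,m-2)$.
\end{prop}

\begin{proof}
Each component of $v$ satisfies $g^{ij}\partial_i\partial_jv=0$, where $g^{ij}$ is the inverse of the induced metric and tends to the identity. So $|x|^{-\gamma}$ is a supersolution for large $|x|$, and the maximum principle bounds $v$. The bound on $\nabla v$ follows from the interior $W^{2,q}$ estimate, with $q>m$, on balls of radius $|x|/2$.
\end{proof}

\section{Catenoids, Lawlor Necks and Calibrations}
\label{review}

We first recall what is known about necks. In codimension one there is the following result of Schoen \cite{Schoen}.

\begin{thm}
\label{schoen}
A complete connected minimal hypersurface in $\R^{m+1}$ which is regular at infinity and has two ends is a catenoid.
\end{thm}

In this paper a \emph{calibration} is a constant $m$-form $\varphi$ with $\varphi(V)\leq1$ for all $V\in G$. By \cite{HarLaw}, $\Re(e^{i\vartheta}dz_1\wedge\ldots\wedge dz_m)$ is a calibration on $\C^m$ for each $\vartheta\in\R$, and the $m$-folds on which it restricts to the volume form are called \emph{special Lagrangian} (SL). The next theorem is due to Lawlor \cite{Lawlor}; see also \cite[Chapter 7]{Harvey}.

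\begin{thm}
\label{lawlor}
A transverse pair $P,Q$ with $\Theta(P,Q)=\pi$ is joined by an embedded SL neck in $P\oplus Q\cong\C^m$, diffeomorphic to $\cS^{m-1}\times\R$.
\end{thm}

Lawlor used these necks to show that a nonzero current $Q-P$ is not area-minimising when $\Theta<\pi$. The other half of this \emph{angle criterion} is due to Nance \cite{Nance}; see again \cite[Chapter 7]{Harvey}. We need it in the following form.

\begin{thm}
\label{nance}
If $\Theta(P,Q)\geq\pi$, there is a calibration $\varphi$ such that $\varphi(-P)=\varphi(Q)=1$.
\end{thm}

Imagi, Joyce and Oliveira dos Santos \cite{IJO} proved that Lawlor's are the only exact embedded SL necks joining a transverse pair. Recently Lee \cite{Lee} characterised them, under an angle condition on the planes, among embedded oriented minimal $m$-folds in $\R^{2m}$ with $H^1(M;\R)=0$. Examples with more ends were built from SL necks by Arezzo and Pacard \cite{ArePac}. For surfaces, where the Weierstrass representation is available, Hoffman and Osserman \cite[Proposition 6.6]{HofOss} classified the complete minimal annuli of total curvature $-4\pi$. The necks of $\S$\ref{ellipsoids} are higher-dimensional counterparts of their annuli.

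Regularity theorems for stationary varifolds near a pair of planes were proved by Becker-Kahn \cite{BK} for two-valued Lipschitz graphs, and by Becker-Kahn, Minter and Wickramasekera \cite{BKMW} under a topological condition on the varifold. In $\S$\ref{local} we assume instead an orientation and a condition on the angles. We use the monotonicity formula and the theorem of Allard \cite{Allard}, \cite[Chapter 5]{Simon}, which we now state. The \emph{density ratio} in $B_r$ is the mass in $B_r$ divided by the volume of an $m$-disc of radius $r$.

\begin{thm}
\label{allard}
There are $\epsilon_0,\gamma_0\in(0,1)$, depending on $m$ and $N$, with the following property. Suppose a stationary integral $m$-varifold in $B_r$ has $0$ in its support and density ratio at most $1+\epsilon_0$ in $B_r$. Then in $B_{\gamma_0r}$ it is a smooth graph of multiplicity one, with scale-invariant bounds on all derivatives.
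\end{thm}

In particular, convergence of stationary integral varifolds is smooth wherever the limit is smooth and has multiplicity one.

\section{The Evolution Equation}
\label{evolution}

Joyce \cite{Joyce} obtains SL $m$-folds, including Lawlor's, from a first-order evolution equation which preserves a finite-dimensional space of linear images of a quadric. We use the same kind of reduction for the second-order equation below. It is the Euclidean version of the equation of motion of a relativistic membrane in orthonormal gauge; see for instance Hoppe \cite{Hoppe}.

\begin{thm}
\label{evolve}
Let $S$ be an $(m-1)$-manifold with a volume form $\mu$, let $I$ be an interval and let $\{\psi_t:t\in I\}$ be a smooth family of immersions $S\rightarrow\R^N$. Let $g_t$ be the induced metric on $S$ and $\rho\mu$ its volume form. Suppose that
\begin{equation}
\label{gauge}
\langle\dot\psi_t,d\psi_t\rangle=0,\qquad|\dot\psi_t|=\rho,
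\end{equation}
where a dot denotes $d/dt$. Then $\Psi(t,u)=\psi_t(u)$ is an immersion of $I\times S$, and it is minimal if and only if
\begin{equation}
\label{second}
\ddot\psi_t+\Div_\mu(\rho^2g_t^{-1}d\psi_t)=0.
\end{equation}
\end{thm}

\begin{proof}
By \eqref{gauge} the Euclidean metric pulls back to $\rho^2dt^2+g_t$. This is positive definite and has volume form $\rho^2dt\wedge\mu$. Its Laplacian is therefore given by
$$\rho^2\Delta w=\ddot w+\Div_\mu(\rho^2g_t^{-1}dw),$$
and $\Psi$ is minimal precisely when $\Delta\Psi=0$.
\end{proof}

\section{Evolving Ellipsoids}
\label{ellipsoids}

Take $S$ to be the unit sphere $\cS^{m-1}\subseteq\R^m$ with its standard volume form. For functions $z_1,\ldots,z_m:I\rightarrow\C\setminus\{0\}$ and a constant $c$, put
\begin{equation}
\label{ansatz}
\psi_t(u)=\big(z_1(t)u_1,\ldots,z_m(t)u_m,\,ct\big)\in\C^m\oplus\R.
\end{equation}
Similar ellipsoids describe spinning branes in Minkowski space \cite{AxeFlo}. Write $r_j=|z_j|$ and $\Pi=r_1^2\cdots r_m^2$. Then
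$$g_t=\sum_jr_j^2du_j^2,\qquad\rho^2=\Pi\sum_j\frac{u_j^2}{r_j^2}\,.$$
A covector $\xi\in\R^m$, restricted to $T_u\cS^{m-1}=u^\perp$, has squared $g_t$-norm $\min_{\lambda\in\R}\sum_j(\xi_j-\lambda u_j)^2/r_j^2$. Evaluating the minimum and using Lagrange's identity,
$$\rho^2g_t^{-1}(\xi,\xi)=\sum_{j<l}\frac{\Pi}{r_j^2r_l^2}\,(u_j\xi_l-u_l\xi_j)^2.$$
The rotation fields $K_{jl}=u_j\partial_l-u_l\partial_j$ preserve $\mu$, so the operator in \eqref{second} is
$$\Div_\mu(\rho^2g_t^{-1}dw)=\sum_{j<l}\frac{\Pi}{r_j^2r_l^2}\,K_{jl}^2w.$$
Now $K_{jl}^2u_k$ is $-u_k$ if $k\in\{j,l\}$ and zero otherwise. Also
$$\langle\dot\psi_t,d\psi_t\rangle=\sum_j\Re(\bar z_j\dot z_j)\,u_jdu_j,\qquad
|\dot\psi_t|^2=\sum_j(|\dot z_j|^2+c^2)u_j^2,$$
and $\sum_ju_jdu_j=0$ on the sphere. Theorem \ref{evolve} thus yields the following.

\begin{thm}
\label{ode}
Suppose that $\Re(\bar z_j\dot z_j)$ is independent of $j$ and that, for all $j$,
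\begin{align}
\label{ode1}
|\dot z_j|^2+c^2&=\frac{\Pi}{r_j^2}\,,\\
\label{ode2}
\ddot z_j&=\sum_{l\neq j}\frac{\Pi}{r_j^2r_l^2}\,z_j.
\end{align}
Then \eqref{ansatz} defines a minimal immersion of $I\times\cS^{m-1}$ in $\C^m\oplus\R$.
\end{thm}

When $c=0$ these conditions are satisfied by solutions of $\dot z_j=\prod_{l\neq j}\bar z_l$, which is the system for Lawlor's necks in \cite{Joyce}. From now on we take $c=1$.

\subsection{Solving the equations}

Fix $a=(a_1,\ldots,a_m)\in\R^m$, write $|a|_\infty=\max_j|a_j|$ and let
$$p(s)=(s-a_1^2)\cdots(s-a_m^2).$$
On $(|a|_\infty^2,\infty)$ the function $p(s)/s$ has positive derivative and increases from $0$ to $\infty$. So it equals $1$ at a unique point $s_0$, and $p'(s)>p(s)/s\geq1$ for $s\geq s_0$. Let $s(t)$ be the maximal solution of
$$\ddot s=2(p'(s)-1),\qquad s(0)=s_0,\qquad\dot s(0)=0.$$
It is even and strictly convex, and $\dot s^2=4(p(s)-s)$. Hence it is defined on $(-\ell,\ell)$ and tends to infinity at both endpoints, where
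$$2\ell=\int_{s_0}^\infty\frac{ds}{\sqrt{p(s)-s}}\,.$$
This is finite because $m\geq3$. Define
\begin{equation}
\label{solution}
z_j=r_je^{i\alpha_j},\qquad r_j^2=s-a_j^2,\qquad\alpha_j(t)=\int_0^t\frac{a_j}{r_j^2}\,dt.
\end{equation}

We check the conditions of Theorem \ref{ode}. We have $\Pi=p(s)$ and $\bar z_j\dot z_j=\frac12\dot s+ia_j$, whose real part is independent of $j$. Moreover
$$r_j^2|\dot z_j|^2=p(s)-s+a_j^2=\Pi-r_j^2,$$
which is \eqref{ode1}. Differentiating $\bar z_j\dot z_j$ gives
$$\bar z_j\ddot z_j=\tfrac12\ddot s-|\dot z_j|^2=p'(s)-\frac{\Pi}{r_j^2}=\sum_{l\neq j}\frac{\Pi}{r_l^2}\,,$$
which is \eqref{ode2}. As $t\rightarrow\pm\ell$ we have $\alpha_j\rightarrow\pm\frac12\theta_j(a)$, where
\begin{equation}
\label{theta}
\theta_j(a)=\int_{s_0}^\infty\frac{a_j\,ds}{(s-a_j^2)\sqrt{p(s)-s}}\,.
\end{equation}

\begin{thm}
\label{family}
For $a\in\R^m$, let $z_j$ be given by \eqref{solution} and let
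$$M_a=\big\{(z_1(t)u_1,\ldots,z_m(t)u_m,t):|t|<\ell,\ u\in\cS^{m-1}\big\}.$$
Then $M_a$ is an embedded neck, diffeomorphic to $\cS^{m-1}\times\R$, joining $\cP_-$ to $\cP_+$, where
$$\cP_\pm=\big\{(e^{\pm i\theta_1(a)/2}y_1,\ldots,e^{\pm i\theta_m(a)/2}y_m,\pm\ell):y\in\R^m\big\}$$
is oriented by the coordinates $y$.
\end{thm}

\begin{proof}
By Theorem \ref{ode}, $\Psi$ is a minimal immersion. It is injective because the last coordinate determines $t$ and no $z_j$ vanishes. It is proper because every $r_j\rightarrow\infty$ as $t\rightarrow\pm\ell$.

Near $t=\pm\ell$ put $R=\sqrt{s}$ and use $y=Ru$ as coordinates. Then $r_j=\sqrt{R^2-a_j^2}$, $dt/dR=O(R^{1-m})$ and $d\alpha_j/dR=O(R^{-1-m})$. So the projection of $\Psi$ to $\cP_\pm$ is $y+O(R^{-1})$, with derivative the identity up to $O(R^{-2})$. The normal component is $O(R^{2-m})$, with derivative $O(R^{1-m})$. Each end is therefore a graph as in Definition \ref{neck}. Finally, $dt\wedge\mu$ is a positive multiple of $dy_1\wedge\ldots\wedge dy_m$ near $t=\ell$ and a negative one near $t=-\ell$.
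\end{proof}

\subsection{The angles between the ends}

We now find the image of the map $\theta=(\theta_1,\ldots,\theta_m)$ given by \eqref{theta}.

\begin{thm}
\label{anglemap}
There is a smooth function $W:\R^m\rightarrow\R$, with positive definite Hessian, such that $\theta=\nabla W$. The map $\theta$ is a diffeomorphism from $\R^m$ onto
$$\mathcal{O}=\{\vartheta\in\R^m:|\vartheta_1|+\ldots+|\vartheta_m|<\pi\}.$$
\end{thm}

\begin{proof}
For $\tau\in(0,\frac{\pi}{2}]$ let $\kappa=\kappa(a,\tau)>|a|_\infty$ be the unique solution of
\begin{equation}
\label{kappa}
p(\kappa^2)=\frac{\kappa^2}{\sin^2\tau}\,,
\end{equation}
and define
$$W(a)=2\int_0^{\pi/2}\kappa(a,\tau)\,d\tau.$$
Put $x=a/\kappa\in(-1,1)^m$ and $D=\sum_l(1-x_l^2)^{-1}-1>0$. Logarithmic differentiation of \eqref{kappa} gives
\begin{equation}
\label{dkappa}
\frac{\partial\kappa}{\partial a_j}=\frac{x_j}{(1-x_j^2)D}\,,\qquad
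\frac{\partial\kappa}{\partial\tau}=-\frac{\kappa\cot\tau}{D}\,.
\end{equation}
Since $D-\sum_j|x_j|/(1-x_j^2)=\sum_j(1+|x_j|)^{-1}-1>0$, we obtain
\begin{equation}
\label{lone}
\sum_j\left|\frac{\partial\kappa}{\partial a_j}\right|<1.
\end{equation}
As $\kappa(0,\tau)=(\sin\tau)^{-1/(m-1)}$ is integrable, \eqref{lone} shows that $W$ is finite. If $a$ stays in a compact set then, since $\kappa\geq\kappa(a,\frac{\pi}{2})$, the point $x$ stays in a compact subset of $(-1,1)^m$ and $1/\kappa$ is bounded. By \eqref{dkappa}, each derivative of $\kappa$ in $a$ of positive order is then bounded uniformly in $\tau$. So $W$ is smooth and we may differentiate under the integral.

As $\tau$ decreases from $\frac{\pi}{2}$ to $0$, $\kappa^2$ increases from $s_0$ to $\infty$, and $\tan\tau=\kappa/\sqrt{p(\kappa^2)-\kappa^2}$. Changing variable by \eqref{dkappa},
$$\frac{\partial W}{\partial a_j}
=2\int_{\sqrt{s_0}}^\infty\frac{a_j\tan\tau}{\kappa^2-a_j^2}\,d\kappa=\theta_j(a).$$
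Integrating \eqref{lone} now shows that $\theta(a)\in\mathcal{O}$. Conversely, let $\vartheta\in\mathcal{O}$. Since $\kappa>|a|_\infty$,
$$W(a)-\langle\vartheta,a\rangle\geq\Big(\pi-\sum_j|\vartheta_j|\Big)|a|_\infty.$$
The left-hand side therefore attains a minimum, and there $\theta(a)=\vartheta$.

It remains to prove that the Hessian of $W$ is positive definite, for then $\nabla W$ is an injective local diffeomorphism. Equation \eqref{kappa} can be written as
$$F(\kappa,a):=\kappa\,\omega(a/\kappa)=(\sin\tau)^{-1/(m-1)},\qquad
\omega(x)=\prod_j(1-x_j^2)^{1/(2m-2)}.$$
The function $\prod_jw_j^{1/(2m-2)}$ is concave on the positive orthant, as its exponents sum to at most $1$, and its first derivatives are positive. Substituting $w_j=1-x_j^2$ shows that the Hessian $\nabla^2\omega$ is negative definite. Fix $\tau$, and let $\kappa',\kappa''$ be the derivatives of $\kappa$ along a line in $\R^m$ with direction $b\neq0$. Differentiating $F=\text{constant}$ once and then twice,
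$$\kappa'\omega+\langle\nabla\omega,b-\kappa'x\rangle=0,\qquad
\frac{\partial F}{\partial\kappa}\,\kappa''=-\frac1\kappa\,\nabla^2\omega(b-\kappa'x,\,b-\kappa'x).$$
If $b-\kappa'x$ were zero, the first equation would give $\kappa'=0$ and so $b=0$. Also $\partial F/\partial\kappa=\omega-\langle x,\nabla\omega\rangle>0$. Hence $\kappa''>0$, and we integrate over $\tau$.
\end{proof}

We can now prove the existence theorem.

\begin{thm}
\label{existence}
Let $\cP,\cQ$ be disjoint oriented affine $m$-planes in $\R^N$ with $\Theta(\cP,\cQ)<\pi$. Then $\cP$ is joined to $\cQ$ by an embedded neck which is diffeomorphic to $\cS^{m-1}\times\R$, is foliated by ellipsoids and lies in the affine span of $\cP\cup\cQ$.
\end{thm}

\begin{proof}
By Theorem \ref{anglemap} there is a unique $a$ such that $\theta(a)$ is the vector of characterising angles. Choose nearest points $X_-\in\cP$ and $X_+\in\cQ$. Then $X_+-X_-$ is nonzero and orthogonal to $P$ and $Q$. After a dilation and a translation we may suppose that $X_\pm=\pm\ell e_0$ for a unit vector $e_0$.

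In the notation of \eqref{normalform}, the span of $\cP\cup\cQ$ has an orthonormal basis consisting of $e_0,e_1,\ldots,e_m$ and those $e_j'$ for which $\theta_j\neq0$. If $\theta_j=0$ then $a_j=0$ by \eqref{theta}, so $z_j$ is real. Hence the map
$$(w_1,\ldots,w_m,h)\mapsto he_0+\sum_j\Big(\Re(e^{i\theta_j/2}w_j)\,e_j+\Im(e^{i\theta_j/2}w_j)\,e_j'\Big)$$
takes $M_a$ isometrically into this span. It sends $\cP_-$ to $\cP$ and $\cP_+$ to $\cQ$.
\end{proof}

The parameters match exactly. Up to isometry, two disjoint oriented planes are described by $m$ angles and a distance, and the necks by the $m$ numbers $a_j$ and a dilation.

\begin{ex}
For $a=0$ every $z_j$ equals a real function $r$ with $\dot r^2=r^{2m-2}-1$, so $M_0$ is the catenoid. For $a=(0,\ldots,0,a_m)$ the neck lies in $\R^{m+2}$, and $\theta_m$ takes every value in $(-\pi,\pi)$. Thus the parallelism forced by Theorem \ref{schoen} is lost already in codimension two. If all the $a_j$ are equal, the neck is foliated by round spheres and the common angle takes every value in $(-\frac{\pi}{m},\frac{\pi}{m})$.
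\end{ex}

\section{The Converse}
\label{converse}

A standard way to show that a minimal submanifold is calibrated is to compare the first variation formula for the radial vector field with Stokes' Theorem. For disjoint planes this leaves an error term, proportional to the distance between the planes times the flux through the neck. We avoid it by dilating only in the directions spanned by $P$ and $Q$.

\subsection{An integral inequality}

\begin{dfn}
Let $P,Q\in G$, let $E$ be their linear span and let $\pr:\R^N\rightarrow E$ be the orthogonal projection. A calibration $\varphi$ is \emph{adapted} to $(P,Q)$ if $\pr^*\varphi=\varphi$ and $\varphi(-P)=\varphi(Q)=1$. For $V\in G$ with orthonormal basis $v_1,\ldots,v_m$ we then put
$$h(V)=\frac1m\sum_{j=1}^m|\pr v_j|^2\in[0,1],\qquad f(V)=h(V)-\varphi(V).$$
\end{dfn}

Adapted calibrations exist when $\Theta\geq\pi$: restrict the form in Theorem \ref{nance} to $E$ and pull it back. By the inequality of arithmetic and geometric means,
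\begin{equation}
\label{amgm}
\varphi(V)\leq|\pr_*V|\leq h(V)^{m/2}\leq h(V).
\end{equation}
So $f\geq0$. Since $m\geq3$, $f(V)=0$ only if $V\perp E$, or $V\subseteq E$ and $\varphi(V)=1$.

\begin{prop}
\label{integral}
Let $\varphi$ be adapted to $(P,Q)$. Let $M$ be a compact oriented immersed minimal $m$-fold with boundary, or a compactly supported integral $m$-current which is stationary away from its boundary and is a smooth $m$-fold with boundary near it. Let $o\in\R^N$, $R>0$ and $\epsilon\geq0$. Suppose that for each $X\in\partial M$ there is $L\in\{-P,Q\}$ such that $w=\pr(X-o)$ satisfies
$$|T_XM-L|\leq\epsilon,\qquad|w|\leq R,\qquad\dist(w,L)\leq\epsilon R.$$
Then $\int_Mf(T_XM)\leq C\epsilon^2R\,{\rm vol}(\partial M)$, where $C$ depends only on $m$ and $N$.
\end{prop}

\begin{proof}
The vector field $w=\pr(X-o)$ has divergence $mh(V)$ along $V$, and $d(\iota_w\varphi)=m\varphi$. On $\partial M$ write $V=T_XM=\nu\wedge\sigma$, with $\nu$ the outward conormal. The first variation formula and Stokes' Theorem give
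$$m\int_Mf=\int_{\partial M}\big(\langle w,\nu\rangle-\varphi(w\wedge\sigma)\big)
=\int_{\partial M}\big(\langle w,\nu\rangle(1-\varphi(V))-\varphi(w^\perp\wedge\sigma)\big),$$
where $w^\perp$ is the component normal to $V$. As $\varphi|_G$ has a maximum at $L$, we have $1-\varphi(V)\leq C\epsilon^2$. For a unit normal $n$, the calibration inequality for $(\cos\alpha\,\nu+\sin\alpha\,n)\wedge\sigma$ gives $\varphi(V)^2+\varphi(n\wedge\sigma)^2\leq1$, so $|\varphi(n\wedge\sigma)|\leq C\epsilon$. Finally $|w^\perp|\leq C\epsilon R$.
\end{proof}

When $\Theta>\pi$ we can make $f$ nondegenerate at the two planes. For a transverse pair, choose orthonormal bases of $P$ and $Q$, and let $x_1,\ldots,x_m,y_1,\ldots,y_m$ be the dual basis of linear forms on $E=P\oplus Q$. For $V\subseteq E$ let
$$\xi(V)=\sum_j\big|x_j|_V\big|^2,\qquad\zeta(V)=\sum_j\big|y_j|_V\big|^2.$$

\begin{prop}
\label{strict}
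Let $\cK$ be a compact set of transverse pairs with $\Theta>\pi$. There is $c_0>0$ such that each pair in $\cK$ has an adapted calibration satisfying
\begin{equation}
\label{stricteq}
\varphi(V)\leq1-c_0\,\xi(V)\zeta(V)\quad\text{for all $V\in G$ with $V\subseteq E$.}
\end{equation}
For any such calibration:
\begin{itemize}
\item[\rm(i)] $f(V)=0$ only if $V=-P$, $V=Q$ or $V\perp E$;
\item[\rm(ii)] $f(V)\geq c_1|V-L|^2$ whenever $L\in\{-P,Q\}$ and $|V-L|\leq c_1$, where $c_1>0$ depends only on $\cK$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the $2m^2$ quadratic forms $|\cdot|^2\pm2\epsilon x_jy_l$ on $E$. They agree with the Euclidean one on $P$ and on $Q$. For small $\epsilon>0$, depending only on $\cK$, they are positive definite and the angle sum measured in each exceeds $\pi$. Apply Theorem \ref{nance} to each of these metrics, average the resulting forms on $E$, and let $\varphi$ be the pull-back of the average. Then $\varphi(-P)=\varphi(Q)=1$.

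Let $V\subseteq E$, and put $\alpha=x_j|_V$, $\beta=y_l|_V$. For small $\epsilon$, the norm of $V$ in the corresponding metric is
$$\sqrt{(1\pm\epsilon\langle\alpha,\beta\rangle)^2-\epsilon^2|\alpha|^2|\beta|^2}
\leq1\pm\epsilon\langle\alpha,\beta\rangle-\tfrac14\epsilon^2|\alpha|^2|\beta|^2.$$
Averaging gives \eqref{stricteq} with $c_0=\epsilon^2/4m^2$. In particular $\varphi$ is a calibration.

Part (i) follows from \eqref{amgm}, because $\xi$ vanishes only at $\pm Q$ and $\zeta$ only at $\pm P$. For (ii), let $V$ be near $Q$ and set $V'=\pr_*V/|\pr_*V|$. Then
$$f(V)\geq h(V)-h(V)^{m/2}+c_0|\pr_*V|\,\xi(V')\zeta(V').$$
Here $h(V)$ and $|\pr_*V|$ are near $1$ and $\zeta(V')$ is near $m$. So $f(V)$ is at least a positive multiple of $1-h(V)+\xi(V')$, while $|V-V'|^2\leq C(1-h(V))$ and $|V'-Q|^2\leq C\xi(V')$. The case $L=-P$ is the same.
\end{proof}

\subsection{The angle criterion for necks}

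We first deal with planes that meet.

\begin{prop}
\label{meet}
If a neck $M$ joins $\cP$ to $\cQ$ and $\cP\cap\cQ\neq\emptyset$, then $\cP\cap\cQ$ is a single point.
\end{prop}

\begin{proof}
We may assume $\cP=P$ and $\cQ=Q$. The coordinates orthogonal to $E$ are harmonic on $M$ and tend to zero at infinity, so $M\subseteq E$. Suppose $P\cap Q$ contains a line. Translating along it to infinity, the two ends converge locally in $C^1$ to $P$ and $Q$. These span $E$, so the ends intersect, at a point $X_0$ say.

The density ratio of $M$ about $X_0$ is at least $2$ in the limit of small radii and tends to $2$ for large radii. By the monotonicity formula $X-X_0$ is everywhere tangent to $M$, so a sheet through $X_0$ is flat. As $M$ is connected and real analytic, it is properly immersed in one $m$-plane. It then covers that plane and has only one end, a contradiction.
\end{proof}

Our main result on necks is the following.

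\begin{thm}
\label{main}
Let $\cP,\cQ$ be oriented affine $m$-planes in $\R^N$, where $m\geq3$.
\begin{itemize}
\item[\rm(i)] If $\cP,\cQ$ are disjoint, they are joined by a neck if and only if $\Theta(\cP,\cQ)<\pi$.
\item[\rm(ii)] If a neck $M$ joins $\cP$ to $\cQ$ and $\Theta(\cP,\cQ)\geq\pi$, then $\Theta(\cP,\cQ)=\pi$, the planes meet in one point and $M$ is an SL $m$-fold in their span.
\end{itemize}
In particular, two disjoint unoriented affine $m$-planes are the ends of a connected orientable minimal $m$-fold if and only if $\beta_1+\ldots+\beta_m<\pi$.
\end{thm}

\begin{proof}
By Theorem \ref{existence} and the remarks after Definition \ref{angles}, it is enough to prove (ii). Let $\varphi$ be any adapted calibration. The affine planes $\pr\cP$ and $\pr\cQ$ meet at some point $o$, since $P$ and $Q$ span $E$. Let $M_R$ be the compact part of $M$ bounded by the graphs over spheres of large radius $R$, with fixed centres, in $\cP$ and $\cQ$. Choose $\gamma\in(\frac{m-2}{2},m-2)$. By Proposition \ref{decay} we can apply Proposition \ref{integral} with $2R$ in place of $R$ and $\epsilon=O(R^{-1-\gamma})$. This gives
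$$\int_{M_R}f=O(R^{m-2-2\gamma})\rightarrow0.$$
So $f$ vanishes on every tangent plane of $M$.

By \eqref{amgm}, the continuous function $h(T_XM)$ takes only the values $0$ and $1$. It tends to $1$ on the ends, so it is identically $1$. Thus $M$ is calibrated by $\varphi$ and lies in a translate of $E$. This translate contains $\cP$ and $\cQ$, which therefore meet. By Proposition \ref{meet} the pair $P,Q$ is transverse.

If $\Theta>\pi$, take $\varphi$ as in Proposition \ref{strict}. Every tangent plane of $M$ is then $-P$ or $Q$. Both occur, which contradicts connectedness. So $\Theta=\pi$. Identify $E$ with $\C^m$ by setting $e_j'=ie_j$ in \eqref{normalform}. Then $-\Re(dz_1\wedge\ldots\wedge dz_m)$ pulls back to an adapted calibration, so $M$ is SL.
\end{proof}

Theorem \ref{main} and Proposition \ref{meet} leave one configuration undecided, that of planes meeting in a single point with $\Theta<\pi$. We make no claim about nonorientable $m$-folds, nor that the $M_a$ are the only necks joining their ends.

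\section{Limits of Minimal $m$-folds}
\label{local}

We finish by finding which transverse double points can arise from the pinching of a neck. A \emph{stationary cycle} in an open set is an integral $m$-current with no boundary there whose associated varifold is stationary.

Fix a transverse pair $Z_0=(P_0,Q_0)$ with $\Theta>\pi$, and a compact neighbourhood $\cK$ of $Z_0$ consisting of such pairs. Adapted calibrations are always taken to satisfy \eqref{stricteq}. Fix also $\delta\in(0,\frac{1}{20})$ so small that, for pairs in $\cK$, the $\delta$-neighbourhoods of the two planes are disjoint outside $B_{1/4}$.

\begin{dfn}
A stationary cycle $M$ in $B_1$ is \emph{close to} $Z=(P,Q)$ if, in the annulus $\{\frac12<|X|<1\}$, it consists of two smooth graphs of multiplicity one. These are to be graphs of normal vector fields $v_L$ over connected domains in $L=-P$ and $L=Q$, oriented as $L$, with $|v_L|+|\nabla v_L|\leq\delta$. The \emph{excess} $e$ is the supremum of $|\nabla v_L|$ over both graphs. We say $M$ is close to $Z$ \emph{at scale $r$}, with excess $e$, if this holds for $r^{-1}M$.
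\end{dfn}

Nothing is assumed about $M$ in $B_{1/2}$. Proposition \ref{integral} supplies the control there, which lets us run an excess decay argument of the usual kind \cite{Allard}, \cite{Simon}.

\begin{prop}
\label{compact}
Let $M_i$ be close to $Z_i\in\cK$ with excess $e_i\rightarrow0$, and suppose $Z_i\rightarrow(P,Q)$. Let $f_i$ be the function $f$ for $Z_i$. Then
\begin{equation}
\label{cacc}
\int_{M_i\cap B_{3/4}}f_i\leq Ce_i^2,
\end{equation}
where $C$ depends only on $\cK$. A subsequence of $M_i$ converges, as varifolds in $B_1$, to the union of a translate of $P$ and a translate of $Q$, each with multiplicity one.
\end{prop}

\begin{proof}
Cut $M_i$ along the graphs over the two spheres $|x|=\frac45$. On each sphere $v_L$ is within $Ce_i$ of a constant $b_L$ with $|b_L|\leq\delta$. Let $o$ be the common point of the two planes $L+\pr b_L$, which is bounded in terms of $\cK$. Proposition \ref{integral} then gives \eqref{cacc}.

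The first variation formula for the radial field bounds the masses. So we may assume that the $M_i$ converge to a stationary varifold $\mathbf{V}$, and that the calibrations converge to one which is adapted to $(P,Q)$ and satisfies \eqref{stricteq}. In the annulus, $\mathbf{V}$ consists of a translate of $P$ and a translate of $Q$. By \eqref{cacc} and Proposition \ref{strict}(i),
$$\mathbf{V}=\mathbf{V}_P+\mathbf{V}_Q+\mathbf{V}_\perp,$$
where the tangent planes of the three parts are, respectively, $P$, $Q$ and planes orthogonal to $E$.

The part $\mathbf{V}_\perp$ is supported in $\bar B_{1/2}$. Take the vector field $X-\pr X$, multiplied by a cut-off function equal to $1$ on $B_{3/4}$. Its divergence is zero along $P$ and $Q$, and is $m$ on $\mathbf{V}_\perp$. Hence $\mathbf{V}_\perp=0$.

Next take the field $\chi b$, where $\chi\in C^\infty_c(B_1)$ and $b$ is a constant vector orthogonal to $Q$. Its divergence along $Q$ is zero. Its divergence along $P$ is the derivative of $\chi$ in the direction of the projection of $b$ to $P$. These projections fill $P$, because $P\cap Q=\{0\}$. So the weight measure of $\mathbf{V}_P$ is locally invariant under translations parallel to $P$. Every slice of $B_1$ parallel to $P$ is connected and meets the annulus, so $\mathbf{V}_P$ is a single translate of $P$. The same applies to $\mathbf{V}_Q$.
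\end{proof}

\begin{prop}
\label{improve}
There exist $\lambda,\eta\in(0,\frac14)$ and $\Lambda>0$ with the following property. Suppose $M$ is close to $Z\in\cK$ with excess $e\leq\eta$, and has density ratio at least $1+\epsilon_0$ in $B_\eta$. Then $M$ is smooth of multiplicity one in $\{\frac{\lambda}{2}<|X|<1\}$. Moreover, $M$ is close at scale $\lambda$, with excess at most $e/2$, to a pair $Z'$ such that $|Z'-Z|\leq\Lambda e$.
\end{prop}

\begin{proof}
We shall fix $\lambda$ and $\Lambda$ in terms of $\cK$ alone. It then suffices to show that any sequence $M_i,Z_i,e_i$ satisfying the hypotheses with $\eta_i\rightarrow0$ has a subsequence satisfying the conclusion.

Pass to the limit given by Proposition \ref{compact}. By monotonicity its density at $0$ is at least $1+\epsilon_0$, so both planes pass through $0$. The convergence is therefore smooth in $B_1\setminus\{0\}$, which gives the first assertion. For each plane $L_i$ of $Z_i$, the graphing function $v_i$ extends to domains exhausting the punctured disc $\{0<|x|<\frac23\}$, and tends to zero smoothly on compact subsets. We identify the $L_i$ with their limit by rotations tending to the identity.

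By \eqref{cacc} and Proposition \ref{strict}(ii), on each compact subset we have $\int|\nabla v_i|^2\leq Ce_i^2$ for large $i$, with $C$ depending only on $\cK$. If $e_i=0$ for infinitely many $i$, we take $Z_i'=Z_i$. Otherwise, subtract suitable constants from the $v_i$ and divide by $e_i$. The resulting functions solve linear elliptic equations whose coefficients converge smoothly to those of the Laplacian. So a subsequence converges smoothly, on compact subsets, to a harmonic function $w$ on the punctured disc with $\int|\nabla w|^2\leq C$. The singularity is removable since the energy is finite. Hence
$$|\nabla w(0)|\leq C,\qquad|\nabla w(x)-\nabla w(0)|\leq C|x|\quad\text{for $|x|\leq\tfrac12$.}$$

Let $Z_i'$ consist of the graphs of the linear maps $e_i\nabla w(0)$ over the two planes of $Z_i$. Then $|Z_i'-Z_i|\leq\Lambda e_i$, with $\Lambda$ depending only on $\cK$. At scale $\lambda$, $M_i$ is a pair of graphs over $Z_i'$ whose heights tend to zero and whose gradients are at most $(C\lambda+o(1))e_i$. We fix $\lambda$ so that $C\lambda<\frac14$.
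\end{proof}

\begin{thm}
\label{regularity}
Let $P_0,Q_0$ be a transverse pair with $\Theta(P_0,Q_0)>\pi$. Let $M_i$ be stationary cycles in $B_2$ converging to $Q_0-P_0$, both as currents and as varifolds. Then, for large $i$, $M_i$ is in $B_{1/2}$ the sum of two smooth minimal graphs, which converge smoothly to $-P_0$ and $Q_0$.
\end{thm}

\begin{proof}
The convergence is smooth away from $0$. Let $X_i\rightarrow0$ be any points in the supports of the $M_i$. Then $M_i-X_i$ is close to $Z_0$ for large $i$, with excess $e_i\rightarrow0$. Let $\rho_i$ be the infimum of the radii at which the density ratio about $X_i$ is at least $1+\epsilon_0$. Then $\rho_i\rightarrow0$.

For large $i$ we can apply Proposition \ref{improve} at the scales $r=1,\lambda,\lambda^2,\ldots$ in turn, for as long as $\eta r>\rho_i$. Indeed, after $k$ steps the excess is at most $2^{-k}e_i$ and the pair is within $2\Lambda e_i$ of $Z_0$, so it stays in $\cK$. We draw two conclusions.

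First, for large $i$, $M_i$ is smooth of multiplicity one in $B_1$ except at one point at most. For by Theorem \ref{allard}, exceptional points have density at least $1+\epsilon_0$, and they tend to $0$. If $X_i$ is one of them then $\rho_i=0$ and the iteration never stops. So there is no other exceptional point within distance $1$ of $X_i$.

Second, the tangent planes at the remaining points of $M_i\cap B_1$ approach $\{\pm P_0,\pm Q_0\}$ uniformly. If not, then along a subsequence there are such points $X_i\rightarrow0$ whose tangent planes stay a fixed distance from this set. Now $\rho_i>0$. Let $r_i$ be the first of our scales with $\eta r_i\leq\rho_i$. The cycles $r_i^{-1}(M_i-X_i)$ are close to pairs tending to $Z_0$, with excess tending to zero. By Proposition \ref{compact}, a subsequence converges to a union of translates of $P_0$ and $Q_0$. The density ratios in $B_{\eta/2}$ are less than $1+\epsilon_0$, so by Theorem \ref{allard} the convergence is smooth near $0$. This contradicts the choice of $X_i$.

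For large $i$, the smooth part of $M_i\cap B_1$ is therefore the disjoint union of two relatively closed minimal $m$-folds. One has tangent planes near $\pm P_0$ and the other near $\pm Q_0$. By monotonicity each has volume $O(r^m)$ in the ball of radius $r$ about the exceptional point, if there is one. Cutting off test fields near that point shows that each is stationary in $B_1$. They converge as varifolds to $P_0$ and $Q_0$ with multiplicity one, and Theorem \ref{allard} completes the proof.
\end{proof}

The necks of $\S$\ref{ellipsoids} show that the conclusion fails for every other transverse pair, provided $N>2m$.

\begin{thm}
Let $P,Q$ be a transverse pair of oriented $m$-planes in $\R^N$, where $m\geq3$ and $N>2m$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $Q-P$ is the limit, as a current and as a varifold, of oriented properly embedded minimal $m$-folds $M_i$ in $B_2$ such that $M_i\cap B_{1/2}$ is connected;
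\item[\rm(ii)] $\Theta(P,Q)\leq\pi$.
\end{itemize}
\end{thm}

\begin{proof}
If $\Theta>\pi$, Theorem \ref{regularity} shows that $M_i\cap B_{1/2}$ consists of two graphs for large $i$. It is disconnected if they are disjoint and is not embedded if they meet. So (i) implies (ii).

If $\Theta=\pi$, let $M$ be the neck of Theorem \ref{lawlor}. If $\Theta<\pi$, choose a unit vector $e_0$ orthogonal to $P$ and $Q$, and let $M$ be the neck joining $P$ to $Q+e_0$ given by Theorem \ref{existence}. In both cases $|X|$ has no critical points far out on the ends, so $M\cap B_R$ is connected for large $R$. The $m$-folds $M_i=(i^{-1}M)\cap B_2$ then satisfy (i) for large $i$.
\end{proof}

\end{document}
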